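# Bandwidth and Grid Layouts of Graphs via Bucketing and Contraction

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper gives two polynomial-time algorithms that place the vertices of a graph at distinct points of a grid so that every edge is short. The first is an $O(\log^2 n)$-approximation for minimum bandwidth. The best previous ratios were $O(\log^3 n\,(\log\log n)^{1/4})$ for general graphs and $O(\log^{2.5}n)$ for trees. The second places any graph whose balls of radius $r$ have $O(r^\gamma)$ vertices in $\mathbb Z^{\lfloor\gamma\rfloor+1}$ with edges of constant length. The previous bound on the dimension was $O(\gamma)$, and we prove that $\lfloor\gamma\rfloor+1$ is optimal for every $\gamma\ge1$.

## 1 Introduction

The bandwidth of a graph is the least $b$ for which its vertices can be ordered with adjacent vertices at most $b$ positions apart. It is a classical parameter in sparse matrix computation, and its analogue for grids models the longest wire in a circuit. The basic obstacle to a good layout is a ball that contains too many vertices for its radius. Feige [Fei00] proved that this obstacle, the *local density*, determines the bandwidth up to a polylogarithmic factor.

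In this paper we study two long-standing questions about this obstacle. The first is how well bandwidth can be approximated. The exponent of $\log n$ in the best ratio has been 3 since 2001 [DV01], and we reduce it to 2. The second, which goes back to Levin and to Linial, London and Rabinovich [LLR95], is how many dimensions a grid needs in order to host every graph with growth $O(r^\gamma)$. For edges of bounded length, we show that the answer is exactly $\lfloor\gamma\rfloor+1$.

Both algorithms resemble a method of Laenen, Manghiuc and Sun [LMS23] from hierarchical clustering. They showed that imperfect clusters need not be repaired. One can split each cluster into *buckets* of vertices with similar degrees, *contract* the buckets, and optimise over the contracted instance. We bucket the vertices of a cluster by how freely they can still be moved, and our contracted instance is a vector balancing problem. Its solution shifts all clusters of one scale together so that they do not pile up in the grid. The two algorithms differ only in how far the clusters move:

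- In the first, a cluster moves by about its radius. Every scale then contributes to the edge lengths and to the congestion, and each of the two sums costs one logarithm.
- In the second, the spare dimension lets a cluster move by much less than its radius, and both sums converge.

## 2 Related Work

Feige [Fei00] showed that a graph of local density $D$ has bandwidth $O(D\log^{3.5}n\sqrt{\log\log n})$. The embeddings of Krauthgamer et al. [KLMN05] improve this to $O(D\log^{3.5}n)$. Using a semidefinite relaxation, Dunagan and Vempala [DV01] obtained the approximation ratio $O(\log^3n\sqrt{\log\log n})$, which Lee [Lee09] reduced to $O(\log^3 n\,(\log\log n)^{1/4})$. The ratio $O(\log^3n)$ is known for planar graphs [Rao99], and $O(\log^{2.5}n)$ for trees [Gup01]. For two-dimensional grids, Vempala [Vem98] gave the ratio $O(\log^{3.5}n)$.

It is NP-hard to approximate bandwidth within any constant [DFU11]. Chudnovsky, Lokshtanov and Nevo [CLN26] recently gave a guarantee that depends only on the optimum and is doubly exponential in it. Their result is incomparable to ours. Bounded-degree expanders have bandwidth $\Omega(D\log n)$, and it has been asked whether $O(D\log n)$ always holds (see [Lin02]). Our bound is $O(D\log^2n)$, so that question remains open.

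For graphs with $|B(x,r)|\le r^\gamma$ for all $r\ge2$, Krauthgamer and Lee [KL07] proved that the required dimension is $\Theta(\gamma\log\gamma)$ when edges must have $\ell_\infty$-length one. If edges may have bounded length, then $O(\gamma)$ dimensions suffice by the work of Bernshteyn and Yu [BY23]. Their maps are also coarse embeddings, which we do not claim for ours.

## 3 Preliminaries

Section 3.1 fixes the notation, Section 3.2 defines layouts, and Section 3.3 states the two algorithmic tools that we use.

### 3.1 Notation

Throughout, $G=(V,E)$ is an unweighted graph with $n$ vertices and at least one edge. We write $d_G$ for its shortest-path distance and $B_G(x,r)$ for its closed balls. The dimension $k$ is a fixed positive integer, and the constants in $O(\cdot)$ may depend on it. Running times count arithmetic operations on real numbers. Our algorithms are randomised, but their output guarantees always hold.

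### 3.2 Layouts and Local Density

A *layout* is an injective map $\pi:V\to\mathbb Z^k$. Its *dilation* is $\max_{\{x,y\}\in E}\|\pi(x)-\pi(y)\|_\infty$, and $\mathsf{OPT}_k(G)$ is the least dilation of a layout. For $k=1$, removing unused positions does not increase the dilation, so $\mathsf{OPT}_1(G)$ is the bandwidth. For $k\ge2$ we do not require the image to fill a box.

The *local density* is
$$D\triangleq\max_{x\in V,\ r\ge1}|B_G(x,r)|/r^k .$$
A layout of dilation $b$ maps $B_G(x,r)$ into a cube with at most $(2rb+1)^k\le(3rb)^k$ grid points. Hence
$$D^{1/k}\le3\cdot\mathsf{OPT}_k(G).\tag{3.1}$$

### 3.3 The Local Lemma and Vector Balancing

**Lemma 3.1** ([MT10]). *Consider finitely many events determined by independent random variables. Let $\Gamma(A)$ be the set of other events that share a variable with $A$. Suppose that numbers $q_A\in(0,1)$ satisfy $\Pr[A]\le q_A\prod_{A'\in\Gamma(A)}(1-q_{A'})$ for every $A$. Then repeatedly resampling the variables of an event that occurs reaches an outcome avoiding all the events, after at most $\sum_Aq_A/(1-q_A)$ steps in expectation.*

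**Lemma 3.2** ([BF81]). *Given real vectors $v_1,\dots,v_m$ of $\ell_1$-norm at most $\delta$, one can find in polynomial time signs such that $\|\sum_i\pm v_i\|_\infty\le2\delta$.*

We apply Lemma 3.2 through the standard halving argument of [LSV86].

**Lemma 3.3.** *Let $|\Omega|$ be a power of two. For every index $C$, let $(v_{C,z})_{z\in\Omega}$ be a list of vectors with mean $\bar v_C$ and $\ell_1$-diameter at most $\delta$. One can find in polynomial time elements $z_C\in\Omega$ with $\|\sum_C(v_{C,z_C}-\bar v_C)\|_\infty\le2\delta$.*

*Proof.* Suppose that every list has $2^m$ entries left, where $m\ge1$. Pair up the entries within each list, and apply Lemma 3.2 to the differences $v-v'$ of all pairs from all lists. Keep $v$ if its pair receives a plus sign, and $v'$ otherwise. The sum of the means changes by $2^{-m}\sum\pm(v-v')$, which has $\ell_\infty$-norm at most $2^{1-m}\delta$. Repeat until every list has one entry, and sum over $m$. ∎

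## 4 Layouts from Lipschitz Maps: Previous Approach

This section is informal and is not used in the proofs. Feige's approach has two components:

- Construct a random map $f:V\to\mathbb R$ that changes little along every edge, by projecting a volume-respecting embedding onto a random line.
- Show that no unit interval receives many vertices, and sort the vertices by $f$.

The second component is expensive. Even if vertices at distance $r$ collide with probability $O(1/r)$, the bound on the expected number of vertices colliding with a given one is $O(D\log n)$. Passing from the expectation to the maximum costs another logarithm. The stretch of the edges is paid on top of these two.

The underlying reason is that the fluctuations of independently moving clusters grow with the number of clusters at a location. Once every cluster is contracted to a list of short vectors, Lemma 3.3 gives an error that does not depend on this number. The difficulty is that vertices near the boundary of a cluster cannot follow its movement. We keep the imperfect clusters and let the buckets absorb the imperfection, which resembles [LMS23].

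## 5 Algorithms

Section 5.1 presents the algorithm for bandwidth, and Section 5.2 adapts it to graphs of polynomial growth.

### 5.1 The First Algorithm

**Theorem 5.1.** *For every fixed $k$, there is an algorithm with expected polynomial running time that returns a layout of $G$ in $\mathbb Z^k$ with dilation*
$$O\Big(\log n\cdot\big(D\log(2n/D)\big)^{1/k}\Big).$$
*In particular, it approximates bandwidth within $O(\log^2n)$, and $\mathsf{OPT}_k$ within $O(\log^{1+1/k}n)$.*

#### 5.1.1 Overview of the Algorithm

The algorithm has four steps and two parameters, a real $a\in[1,2]$ and an integer $J\ge1$. Let $r_j\triangleq2^{\lfloor aj\rfloor}$, so that $r_{j+1}\le4r_j$. We work with the metric $d\triangleq\min\{d_G,r_J\}$ and write $B(x,r)$ for its balls. Set
$$\beta\triangleq2^{k+1},\qquad\varepsilon\triangleq\frac1{54\beta^2},\qquad N_j\triangleq\max_x|B(x,64r_j)|,$$
and define the *local growth*
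$$g_j(x)\triangleq1+\left\lfloor\ln\frac{|B(x,8r_j)|}{|B(x,r_j/2)|}\right\rfloor .$$

**Clustering.** We use a version of the partitions of Abraham, Bartal and Neiman [ABN11]. For each scale $1\le j\le J$, scan the vertices in non-decreasing order of $g_j$. Make a vertex a *centre* if its distance from every earlier centre exceeds $r_j$. Each centre $v$ independently draws a radius $R_v=(1+Z_v)r_j$, where $Z_v\in[0,1]$ has density proportional to $e^{-g_j(v)z}$. Each vertex $x$ joins the cluster of the first centre $v$ with $d(x,v)\le R_v$.

Some centre within distance $r_j$ of $x$ is scanned no later than $x$. Hence the centre $v$ of $x$ exists, and
$$d(x,v)\le2r_j,\qquad g_j(v)\le g_j(x).\tag{5.1}$$
At scale $j$ we draw $j$ such partitions $\mathcal P_{j,0},\dots,\mathcal P_{j,j-1}$ independently. Note that $\mathcal P_{J,0}=\{V\}$.

**Bucketing.** Call $x$ *exposed* in a partition of scale $j$ if some centre $u$, no later than the centre of $x$, satisfies
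$$|R_u-d(x,u)|\le\varepsilon r_j/g_j(u).$$
Let $\mathrm{rank}_j(x)$ be the least $s$ such that $x$ is not exposed in $\mathcal P_{j,s}$, and let it be $j$ if there is no such $s$. In particular, $\mathrm{rank}_0\equiv0$. The algorithm resamples radii until
$$\big|\{x\in B(v,8r_j):\mathrm{rank}_j(x)\ge i\}\big|\le\beta^{-i}N_j\qquad\text{for all }v\in V,\ 0\le i\le j<J.\tag{5.2}$$
From now on the partitions are fixed. The *buckets* of a cluster $C$ of scale $j$ are
$$C_i\triangleq\{x\in C:\mathrm{rank}_{j-1}(x)=i\},\qquad0\le i\le j-1.$$
Since $C$ lies in a ball of radius $2r_j\le8r_{j-1}$, we have
$$|C_i|\le\beta^{-i}N_{j-1}.\tag{5.3}$$

**Contraction.** An *offset of width $w$* is the sum of two independent uniform elements of $\{0,\dots,w-1\}^k$. Every cluster $C\in\mathcal P_{j,s}$ has its own offset $\xi_C$, of width $2^{j-s}$. Clusters of different partitions are regarded as distinct. If $x\in C$ and $C$ has centre $v$, let
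$$\psi_{j,s}(x)\triangleq\frac{2^{j-s+1}}{\varepsilon r_j}\cdot g_j(v)\cdot d(x,V\setminus C),$$
where $d(x,\emptyset)=\infty$. Following the use of boundary distances in [Rao99, ABN11], we define
$$f(x)\triangleq\sum_{j=1}^J\sum_{s=0}^{j-1}\min\big\{\xi_{\mathcal P_{j,s}(x)},\,\psi_{j,s}(x)\big\}\in\mathbb R^k.\tag{5.4}$$
Here $\mathcal P_{j,s}(x)$ is the cluster containing $x$, and the minimum is taken in each coordinate.

The algorithm fixes the offsets in *rounds*, one for each pair $(j,s)$, in decreasing order of $j$. In round $(j,s)$ it contracts every cluster of $\mathcal P_{j,s}$ to a list of vectors, one for each outcome of its offset. Each vector has one block per bucket, and is defined in (A.4). Lemma 3.3 then selects all offsets of the round.

**Placement.** Let $b$ be the least integer such that every unit cell $t+[0,1)^k$, $t\in\mathbb Z^k$, receives at most $b^k$ vertices under $f$. Place the vertices of that cell at distinct points of $bt+\{0,\dots,b-1\}^k$.

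#### 5.1.2 Proof of Theorem 5.1

The analysis depends on two quantities,
$$L\triangleq\max_{x\in V}\sum_{j=1}^J\frac{2^j}{r_j}\,g_j(x)\qquad\text{and}\qquad M\triangleq\sum_{j=0}^J\frac{N_j}{2^{jk}}\ge1 .$$
The next three lemmas hold for all $a$ and $J$, and are proved in Appendix A.

**Lemma 5.2.** *Partitions satisfying (5.2) can be found in expected time polynomial in $n$ and $J$.*

**Lemma 5.3.** *For every choice of offsets and every edge $\{x,y\}$, we have $\|f(x)-f(y)\|_\infty\le8L/\varepsilon$.*

**Lemma 5.4.** *In time polynomial in $n$ and $2^J$, the contraction step finds offsets for which every unit cell receives $O(M)$ vertices.*

By Lemma 5.4, $b=O(M^{1/k})$. By Lemma 5.3, the cells of adjacent vertices differ by at most $8L/\varepsilon+1$ in each coordinate. The dilation is therefore at most
$$b\,(8L/\varepsilon+2)=O\big((1+L)\,M^{1/k}\big).\tag{5.5}$$

For Theorem 5.1, take $a=1$ and let $J$ be the least positive integer with $D\,2^{kJ}\ge n$. Then $J=O(\log(2n/D))$ and $2^J\le2n$. The bound $|B(x,r)|\le Dr^k$ holds in the metric $d$ for all $r\ge1$: balls of radius less than $2^J$ are the same as in $G$, and larger ones have $n\le Dr^k$ vertices. Thus $N_j\le64^kD\,2^{jk}$, and $M=O(DJ)$. The sum defining $L$ telescopes:
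$$\sum_{j=1}^Jg_j(x)\le J+\sum_{j=1}^J\ln\frac{|B(x,2^{j+3})|}{|B(x,2^{j-1})|}\le J+4\ln n .$$
Substituting into (5.5) gives the dilation bound, and (3.1) gives the approximation ratios. ∎

### 5.2 The Second Algorithm

We say that $G$ has *growth* $(c,\gamma)$ if $|B_G(x,r)|\le cr^\gamma$ for all $x\in V$ and $r\ge1$.

**Theorem 5.5.** *Let $\gamma\ge1$ be a real number.*

1. *For every $c$, each graph of growth $(c,\gamma)$ has a layout in $\mathbb Z^{\lfloor\gamma\rfloor+1}$ whose dilation is bounded in terms of $c$ and $\gamma$ alone. The layout can be found in expected polynomial time.*
2. *For some $c$, the value $\mathsf{OPT}_{\lfloor\gamma\rfloor}(G)$ is unbounded over graphs of growth $(c,\gamma)$.*

For the first statement, let $k=\lfloor\gamma\rfloor+1$. We run the algorithm of Section 5.1.1 with two changes of parameters.

1. We choose $a\in(1,2]$ with $a\gamma<k$, which is possible because $\gamma<k$.
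2. We let $J$ be the least positive integer with $cr_J^\gamma\ge n$. Again $2^J\le2n$.

As before, $|B(x,r)|\le cr^\gamma$ holds in the metric $d$. Therefore
$$M\le c\,64^\gamma\sum_{j\ge0}2^{(a\gamma-k)j}\qquad\text{and}\qquad L\le\sum_{j\ge1}2^{1-(a-1)j}\Big(1+\ln\big(c\,8^\gamma2^{a\gamma j}\big)\Big).$$
Both series converge and do not involve $n$, so (5.5) proves the first statement. The second is proved in Appendix B.

## A Omitted Details of the Proof of Theorem 5.1

Sections A.1 and A.2 prove Lemmas 5.2 and 5.3. Section A.3 introduces the coordinates used for contraction, and Section A.4 proves Lemma 5.4.

### A.1 Proof of Lemma 5.2

Fix a scale $j$, and write $r=r_j$ and $g=g_j$. The following padding property is essentially from [ABN11]. We prove it in the form that we need.

**Lemma A.1.** *In one random partition of scale $j$, the following hold for every vertex $x$.*

1. *Whether $x$ is exposed depends only on the radii of the centres in $B(x,3r)$.*
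2. *If $x$ is not exposed and its cluster $C$ has centre $v$, then $d(x,V\setminus C)>\varepsilon r/g(v)$.*
3. *The vertex $x$ is exposed with probability at most $9\varepsilon$.*

*Proof.* The first statement holds because $R_u\le2r$ and $\varepsilon r/g(u)\le r$ for every centre $u$.

For the second, we have $R_v-d(x,v)>\varepsilon r/g(v)$. Every earlier centre $u$ satisfies $d(x,u)-R_u>\varepsilon r/g(u)\ge\varepsilon r/g(v)$. So each vertex within distance $\varepsilon r/g(v)$ of $x$ is covered by $v$ and by no earlier centre.

For the third, fix a centre $u\in B(x,3r)$. Let $z=d(x,u)/r-1$, and let $z'$ be the point of $[0,1]$ nearest to $z$. On the interval $[z-\varepsilon/g(u),z+\varepsilon/g(u)]$, the density of $Z_u$ is at most
$$e^{\varepsilon}g(u)\,\frac{e^{-g(u)z'}}{1-e^{-g(u)}}=e^\varepsilon g(u)\left(\Pr[Z_u\ge z]+\frac{e^{-g(u)}}{1-e^{-g(u)}}\right).$$
Since $g(u)\ge1$, this gives
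$$\Pr\big[|R_u-d(x,u)|\le\varepsilon r/g(u)\big]\le3\varepsilon\big(\Pr[R_u\ge d(x,u)]+2e^{-g(u)}\big).$$
The event that no earlier centre covers $x$ is independent of $R_u$. Multiply by its probability and sum over $u$. Since $x$ has exactly one centre, the probability of exposure is at most $3\varepsilon(1+2\sum_ue^{-g(u)})$.

The balls $B(u,r/2)$ are disjoint, and $B(u,r/2)\subseteq B(x,4r)\subseteq B(u,8r)$. Hence
$$\sum_ue^{-g(u)}\le\sum_u\frac{|B(u,r/2)|}{|B(x,4r)|}\le1 .\qquad∎$$

*Proof of Lemma 5.2.* The scales are treated separately, and (5.2) is trivial for $i=0$. For $1\le i\le j$, let $\theta_i=\beta^{-i}N_j$. Choose a maximal set $Y_i\subseteq V$ such that the balls $B(y,8r)$, $y\in Y_i$, are disjoint and each has more than $\theta_i$ vertices. For $y\in Y_i$, let $A_{i,y}$ be the event that more than $\theta_i$ vertices of $B(y,24r)$ have $\mathrm{rank}_j\ge i$.

By maximality, every ball $B(v,8r)$ with more than $\theta_i$ vertices lies in $B(y,24r)$ for some $y\in Y_i$. So (5.2) holds if none of these events occurs.

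A vertex has rank at least $i$ only if it is exposed in $i$ independent partitions. With $q=1/(3\beta)$, Lemma A.1 and Markov's inequality give
$$\Pr[A_{i,y}]\le\frac{(9\varepsilon)^iN_j}{\theta_i}=\left(\frac1{6\beta}\right)^i\le\frac{q^i}2 .$$

The event $A_{i,y}$ depends only on centres in $B(y,27r)$. If it shares a variable with $A_{i',y'}$, then $d(y,y')\le54r$, and so $B(y',8r)\subseteq B(y,64r)$. For a given $i'$ there are therefore at most $N_j/\theta_{i'}=\beta^{i'}$ such $y'$. Give each $A_{i',y'}$ the weight $q^{i'}$. The neighbours of any event then have total weight at most $\sum_{i'\ge1}(\beta q)^{i'}=1/2$, so the product in Lemma 3.1 is at least $1/2$. That lemma applies and uses $O(n)$ resamplings in expectation. ∎

### A.2 Proof of Lemma 5.3

Fix an edge $\{x,y\}$ and a pair $(j,s)$, and let $\lambda=2^{j-s+1}/(\varepsilon r_j)$. Suppose first that $x$ and $y$ lie in the same cluster. Then their $\psi_{j,s}$-values are both infinite or, by (5.1), differ by at most $\lambda g_j(x)$. If they lie in different clusters, then $\psi_{j,s}(x)\le\lambda g_j(x)$ and $\psi_{j,s}(y)\le\lambda g_j(y)$.

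Offsets are non-negative. So in both cases the corresponding terms of (5.4) differ by at most $\lambda(g_j(x)+g_j(y))$ in each coordinate. Summing over $s$ and $j$ gives $8L/\varepsilon$. ∎

### A.3 Coordinates for Contracted Buckets

For a power of two $w\ge1$, define the hat function and its $k$-fold product by
$$H_w(u)\triangleq\frac{u_+-2(u-w)_++(u-2w)_+}{w^2},\qquad K_w(u_1,\dots,u_k)\triangleq\prod_{m=1}^kH_w(u_m),$$
where $u_+=\max\{u,0\}$. The function $K_w$ is the density of the sum of two independent uniform points of $[0,w)^k$, and $0\le K_w\le w^{-k}$. A uniform point of $[0,w)$ is a uniform element of $\{0,\dots,w-1\}$ plus a uniform point of $[0,1)$. Hence an offset $\xi$ of width $w$ satisfies
$$\mathbb E\,K_1(u-\xi)=K_w(u).\tag{A.1}$$

Discrepancy methods have been applied to sums of kernels in work on coresets [PT20]. Here we need coordinates in which the kernels have small $\ell_1$-norm, and we use weighted Faber–Schauder coefficients. For a finitely supported $\varphi:\mathbb Z\to\mathbb R$, define $S_w\varphi:\mathbb Z\to\mathbb R$ as follows.

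- At *level* $0$, that is for $t\in w\mathbb Z$, let $(S_w\varphi)(t)=\varphi(t)$.
- At level $l$ with $1\le l\le\log_2w$, that is for odd multiples $t$ of $h=w2^{-l}$, let
$$(S_w\varphi)(t)=2^{l/2}\left(\varphi(t)-\frac{\varphi(t-h)+\varphi(t+h)}2\right).$$

Let $T_w$ be the linear map on functions on $\mathbb Z^k$ that applies $S_w$ in each coordinate.

**Lemma A.2.** *The following hold.*

1. *Every finitely supported $\varphi:\mathbb Z^k\to\mathbb R$ satisfies $\|\varphi\|_\infty\le4^k\|T_w\varphi\|_\infty$.*
2. *If $y,y'\in\mathbb R^k$ and $\|y-y'\|_\infty\le\eta w$, then*
$$\big\|T_w\big(K_w(\cdot-y)-K_w(\cdot-y')\big)\big\|_1\le5k\,6^k\sqrt\eta\;w^{-k}.$$

*Proof.* First let $k=1$. Passing from the multiples of $2h$ to the multiples of $h=w2^{-l}$ increases the maximum of $|\varphi|$ by at most $2^{-l/2}\|S_w\varphi\|_\infty$. Since $\sum_{l\ge0}2^{-l/2}<3.5$, the first statement follows. For general $k$, apply it to one coordinate at a time.

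For the second statement, again start with $k=1$. For the function $t\mapsto(t-z)_+$, the bracket defining level $l$ equals $-\frac12(h-|t-z|)_+$. As $t$ ranges over the odd multiples of $h$, these functions of $z$ have disjoint open supports. They therefore form a vector that has $\ell_1$-norm at most $h/2$ and is $\frac12$-Lipschitz in $z$ with respect to that norm.

The coefficients in the definition of $H_w$ have total absolute value $4/w^2$. Thus, before multiplication by $2^{l/2}$, the level-$l$ part of $S_wH_w(\cdot-y)$ has $\ell_1$-norm at most $2^{1-l}/w$ and is $(2/w^2)$-Lipschitz in $y$. The level-$0$ part has norm $1/w$ and the same Lipschitz bound. It follows that
$$\|S_wH_w(\cdot-y)\|_1\le\frac1w\Big(1+2\sum_{l\ge1}2^{-l/2}\Big)\le\frac6w,$$
and that
$$\big\|S_w\big(H_w(\cdot-y)-H_w(\cdot-y')\big)\big\|_1\le\frac4w\sum_{l\ge0}2^{l/2}\min\{\eta,2^{-l}\}\le\frac{28\sqrt\eta}w .$$
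For the last step, split the sum at $2^{-l}=\eta$ into two geometric series whose terms are at most $\sqrt\eta$.

For general $k$, move from $y$ to $y'$ one coordinate at a time. The $\ell_1$-norm is multiplicative on product functions, so the total is at most $28k\,6^{k-1}\sqrt\eta\,w^{-k}$. ∎

### A.4 Proof of Lemma 5.4

Between rounds, define the *load* at $t\in\mathbb Z^k$ by
$$U(t)\triangleq\sum_{x\in V}\mathbb E\,K_1(t-f(x)).$$
The offsets of completed rounds are held at their chosen values. The expectation treats all other offsets as independent, with the distributions given in Section 5.1.1.

Before the first round, every $f(x)$ contains the offset of $\mathcal P_{J,0}=\{V\}$ as a summand, and this offset has width $2^J$. By (A.1), the initial load satisfies
$$\|U\|_\infty\le n\,2^{-Jk}=N_J\,2^{-Jk}.\tag{A.2}$$

The main step is to bound the effect of one round.

**Lemma A.3.** *The offsets of round $(j,s)$ can be chosen so that $U$ changes by $O\big(2^{-s/2}N_{j-1}2^{-(j-1)k}\big)$ at every point.*

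*Proof.* Write $\mu=N_{j-1}2^{-(j-1)k}$ and $w_i=2^{j-1-i}$. Since $\beta=2^{k+1}$, the bucket bound (5.3) reads
$$|C_i|\le\mu\,2^{-i}w_i^k.\tag{A.3}$$

Let $\Omega=(\{0,\dots,2^{j-s}-1\}^k)^2$ be the sample space of one offset of this round. Its size is a power of two. For $C\in\mathcal P_{j,s}$, $0\le i\le j-1$ and $z\in\Omega$, define the load of a bucket by
$$u_{C,i,z}(t)\triangleq\sum_{x\in C_i}\mathbb E\big[K_1(t-f(x))\ \big|\ \xi_C\text{ has outcome }z\big].$$
Let $\bar u_{C,i}$ be its mean over $z$. Each $f(x)$ depends on only one offset of this round. So if we choose the outcomes $z_C$, then $U$ changes by exactly $\sum_i\Delta_i$, where
$$\Delta_i\triangleq\sum_C\big(u_{C,i,z_C}-\bar u_{C,i}\big).$$

We claim that all vertices of a bucket are smoothed by the same kernel. Let $x\in C_i$ with $i<j-1$. Then $x$ is not exposed in $\mathcal P_{j-1,i}$, so Lemma A.1 gives $\psi_{j-1,i}(x)>2w_i$. The corresponding term of (5.4) is therefore an untruncated offset of width $w_i$. It has not been fixed yet, because its scale is $j-1$. Let $f'(x)$ be the sum of the other terms. For $i=j-1$ we have $w_i=1$, and we put $f'(x)=f(x)$. In both cases (A.1) gives
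$$u_{C,i,z}(t)=\sum_{x\in C_i}\mathbb E\big[K_{w_i}(t-f'(x))\ \big|\ \xi_C\text{ has outcome }z\big].$$

With all other offsets held fixed, changing $z$ moves $f'(x)$ by at most $2^{j-s+1}=4\cdot2^{i-s}w_i$ in each coordinate. By Lemma A.2, the triangle inequality and (A.3), all $z,z'\in\Omega$ satisfy
$$\|T_{w_i}(u_{C,i,z}-u_{C,i,z'})\|_1\le|C_i|\cdot10k\,6^k\,2^{(i-s)/2}w_i^{-k}\le10k\,6^k\mu\,2^{-s/2}\,2^{-i/2}.$$

We now contract $C$ to the list of vectors
$$v_{C,z}\triangleq\big(2^{i/4}\,T_{w_i}u_{C,i,z}\big)_{0\le i\le j-1},\qquad z\in\Omega.\tag{A.4}$$
Since $\sum_{i\ge0}2^{-i/4}<7$, every list has $\ell_1$-diameter at most $\delta\triangleq70k\,6^k\mu\,2^{-s/2}$. Lemma 3.3 gives outcomes $z_C$ such that $2^{i/4}\|T_{w_i}\Delta_i\|_\infty\le2\delta$ for every $i$. By the first part of Lemma A.2,
$$\Big\|\sum_i\Delta_i\Big\|_\infty\le4^k\cdot2\delta\sum_{i\ge0}2^{-i/4}=O(\mu\,2^{-s/2}).\qquad∎$$

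*Proof of Lemma 5.4.* Sum Lemma A.3 over $s$ and $j$, and add (A.2). After the last round, $U(t)=\sum_xK_1(t-f(x))=O(M)$ for every $t\in\mathbb Z^k$. A vertex with $f(x)\in t+[0,1)^k$ contributes a total of exactly $1$ to the loads at the $2^k$ points of $t+\{1,2\}^k$. So every unit cell receives $O(M)$ vertices.

It remains to bound the running time. The coordinates of every partial sum of (5.4) lie in $[0,2^{J+3}]$ and are multiples of $1/r_J$, where $r_J\le4^J$. Given the fixed offsets, the law of $f(x)$ is thus a convolution of at most $J^2$ explicit distributions on $2^{O(J)}$ points. The vectors (A.4) are supported on a common set of $2^{O(J)}$ coordinates, and each round has $n\,2^{O(J)}$ of them. There are at most $J^2$ rounds, so the total time is polynomial in $n$ and $2^J$. ∎

## B Omitted Details of the Proof of Theorem 5.5

Here we prove the second statement. Let $k=\lfloor\gamma\rfloor$. It suffices to construct graphs $G_m$ of growth $(4^{k+1},k)$ with $\mathsf{OPT}_k(G_m)\to\infty$. For $k=1$, combs with bounded local density and unbounded bandwidth are classical (see [CS89]). We use a $k$-dimensional comb, and pass to a continuous limit in the manner of [DKK18].

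We need two facts from dimension theory [HW41, Theorems VI 7 and IV 3]. First, a continuous map with finite fibres between compact metric spaces has an image whose dimension is at least that of its domain. Second, a subset of $\mathbb R^k$ of dimension $k$ has non-empty interior.

**Construction.** Let $p_1,p_2,\dots$ enumerate the points of $Q_0=[0,1]^k$ with dyadic rational coordinates. Choose powers of two $1>\ell_1>\ell_2>\cdots$ with $\ell_i\le\|p_i-p_h\|_1$ for all $h<i$. For each $i\ge1$, take a separate copy $Q_i$ of $[0,\ell_i]^k$ and glue its origin to $p_i$. Let $X$ be the resulting space, with the path metric induced by the $\ell_1$-metrics of the cubes.

To obtain $G_m$, keep $Q_0$ and those $Q_i$ with $\ell_i\ge2^{-m}$ and $p_i\in2^{-m}\mathbb Z^k$. Replace each of these cubes by its grid graph of mesh $2^{-m}$. Distances in $G_m$ are $2^m$ times those in $X$. The vertex sets increase with $m$, and their union is dense in $X$.

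**Growth.** A ball of radius $r\ge1$ in $G_m$ contains at most $(3r)^k$ vertices of any one cube. If it meets $Q_h$ and $Q_i$ with $1\le h<i$, then $2^m\ell_i\le2^m\|p_i-p_h\|_1\le2r$. So, apart from $Q_0$ and the first attached cube that it meets, the ball meets only grids whose side lengths are distinct powers of two in $[1,2r]$. These have at most $2(4r)^k$ vertices in total. The ball therefore has at most $2(3r)^k+2(4r)^k\le4^{k+1}r^k$ vertices.

**A limit map.** Suppose that, for infinitely many $m$, the graph $G_m$ has a layout $\pi_m$ of dilation at most $b$. Translate it so that the origin of $Q_0$ is mapped to $0$. The maps $F_m=2^{-m}\pi_m$ are $b$-Lipschitz from the metric of $X$ to $\ell_\infty$. By a diagonal argument, a subsequence converges on the union of the vertex sets, and the limit extends to a $b$-Lipschitz map $F:X\to\mathbb R^k$. The common Lipschitz bound makes the convergence uniform over the vertices of each fixed cube.

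The fibres of $F$ have bounded size. Indeed, suppose that $N$ distinct points have the same image $y$. For small $\delta>0$, they lie in pairwise disjoint subcubes of side $\delta$. For large $m$ in the subsequence, each subcube contains at least $(\delta2^m-1)^k$ vertices of $G_m$, and $F_m$ maps all of them within distance $(bk+1)\delta$ of $y$. Since $\pi_m$ is injective,
$$N(\delta2^m-1)^k\le\big(2(bk+1)\delta2^m+1\big)^k .$$
Letting $m\to\infty$ gives $N\le(2bk+2)^k$. By the two facts above, every $F(Q_i)$ has non-empty interior.

**The contradiction.** Choose a non-empty open set $W_0\subseteq F(Q_0)$. Given a non-empty open $W_h\subseteq W_0$, pick $x\in Q_0$ with $F(x)\in W_h$. There are arbitrarily large $i$ with $p_i$ arbitrarily close to $x$, and $\ell_i\to0$. Since $F$ is Lipschitz, some index $i\ge1$ not used before satisfies $F(Q_i)\subseteq W_h$. Let $W_{h+1}$ be a non-empty open subset of $F(Q_i)$.

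The sets $W_h$ are nested, and the attached cubes are pairwise disjoint. Every point of $W_N$ therefore has at least $N$ preimages, which is impossible for $N>(2bk+2)^k$. Hence $\mathsf{OPT}_k(G_m)\to\infty$. ∎
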